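# Dimension-free stability of Gaussian optimality in Brascamp–Lieb and entropy power inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Courtade, Cuff and Verdú proved that Gaussian inputs optimize the entropic Brascamp–Lieb inequality for Gaussian channels. We prove that the deficit of any input is at least $c_*\kappa$ times its squared Hellinger distance to the Gaussian optimizers. Here $c_*$ is a universal constant and $\kappa$ is an explicit eigenvalue of the data. The best possible constant is at most $4\kappa$, so it is determined up to a universal factor. We obtain dimension-free stability for the functional Brascamp–Lieb inequality and for Barthe's reverse inequality. We also obtain a dimension-free stability estimate of optimal order for the entropy power inequality, with no assumption beyond finite entropy.

## 1. Results

### 1.1 Previous work

Liu, Courtade, Cuff and Verdú [1] extended the entropic duality of Carlen and Cordero-Erausquin [2] to random transformations (their Theorem 1). They proved Gaussian optimality for Gaussian channels (their Theorem 2), and gave an entropic form of Barthe's reverse inequality [3]. Gaussian optimality was later extended to forward–reverse inequalities [4, 5] and to inputs with independent blocks [6]. Equality cases were found in [7, 8].

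The strongest stability results we know of are the following.

* **Functional Brascamp–Lieb inequality.** Following Christ [9] and Bennett–Christ [10], Ammari [11] proved quadratic Hellinger stability for all extremizable data. Ammari and Figalli [12] treated data without extremizers. These theorems concern deterministic linear maps, and the constants in [11, 12] depend on the datum in an unspecified way. Uniform control of the constants and the reverse inequality are left open in [11].
* **Entropy power inequality.** There are quantitative results under hypotheses such as log-concavity [13, 14]. In general, stability fails in relative entropy and in $W_2$ [13]. Without hypotheses, El Fartass, Gavalakis and Kontoyiannis [15] proved qualitative $L^1$ stability in fixed dimension, with no rate.
* **Gaussian logarithmic Sobolev inequality.** Dimension-free stability is due to Dolbeault, Esteban, Figalli, Frank and Loss [16].

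### 1.2 The main theorem

We write $\gamma$ for the standard Gaussian measure, $D(\cdot)$ for relative entropy with respect to $\gamma$, and $h$ for differential entropy. The squared Hellinger distance is
$$H^2(P,Q)=\tfrac12\int\big(\sqrt{dP}-\sqrt{dQ}\big)^2\ \ge\ \tfrac18\|P-Q\|_1^2 .$$
Tensors carry the Hilbert–Schmidt norm $|\cdot|$. The constants in $\lesssim$ and $\asymp$ are universal, and those in $\lesssim_s$ depend only on $s$. **No implicit constant depends on a dimension.**

A *datum* consists of a Euclidean space $E=E_1\oplus\dots\oplus E_k$ with coordinate projections $\pi_i$, finitely many linear contractions $B_j:E\to F_j$, and weights $d_i,c_j>0$ such that
$$K:=\sum_i\pi_i\Big(d_iI-\sum_jc_jM_j\Big)\pi_i\succeq0,\qquad M_j:=B_j^*B_j .$$
Let $X=(X^1,\dots,X^k)\sim\mu$ have independent blocks, with $D(\mu)<\infty$. Consider the Gaussian channels
$$Y_j=B_jX+(I-B_jB_j^*)^{1/2}Z_j,$$
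where $Z_j\sim\gamma$ is independent of $X$. The *deficit* is
$$
\begin{aligned}
\delta(\mu)&=\sum_id_iD(X^i-\mathbb EX^i)-\sum_jc_jD(Y_j-\mathbb EY_j)\\
&=\sum_jc_jh(Y_j)-\sum_id_ih(X^i)+\tfrac12\operatorname{tr}(K\operatorname{Cov}X)-\text{const}.
\end{aligned}\tag{1}
$$
For $k=1$ this is the problem of [1, Theorem 2], in coordinates where the optimizer is $\gamma$ (see Corollary 3). Noiseless channels with $K=0$ give the geometric form of the inequality of [6].

Call $T\in E^{\otimes p}$ *block-diagonal* if $T=\sum_iT^i$ with $T^i\in E_i^{\otimes p}$. For such $T$ and $p\ge2$, put
$$Q_p(T)=\sum_id_i|T^i|^2-\sum_jc_j|B_j^{\otimes p}T|^2 .$$
Let a superscript $(a)$ denote action on the $a$-th index. For every $a$,
$$Q_p(T)=\langle K^{(a)}T,T\rangle+\sum_jc_j\big\langle(M_j^{(a)}-M_j^{\otimes p})T,T\big\rangle\ge0.\tag{2}$$
On symmetric block-diagonal tensors, define
$$\mathcal J=\ker Q_2,\qquad \kappa=\min\{\text{least positive eigenvalue of }Q_2,\ \text{least eigenvalue of }Q_3\}.$$
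The first entry is omitted if $Q_2=0$. Finally, let
$$\mathcal G=\{\mathcal N(m,I+N):\ m\in E,\ N\in\mathcal J,\ I+N\succ0\}.\tag{3}$$

**Theorem 1.** *There is a universal constant $c_*>0$ such that, for every datum and every $\mu$ as above,*
$$\boxed{\ \delta(\mu)\ \ge\ c_*\,\kappa\,\inf_{G\in\mathcal G}H^2(\mu,G).\ }$$
*Every $G\in\mathcal G$ has $\delta(G)=0$. For every datum, the inequality becomes false if $c_*\kappa$ is replaced by a number larger than $4\kappa$.*

Define $\tilde\kappa\le\kappa$ in the same way as $\kappa$, but using all block-diagonal tensors, symmetric or not.

**Proposition 2.** *The following are equivalent: $\tilde\kappa>0$; $\kappa>0$; every $\mu$ with $\delta(\mu)=0$ is Gaussian. Moreover, $\tilde\kappa$ is unchanged when each $B_j$ is replaced by $B_j\otimes I_n$ on $E\otimes\mathbb R^n$.*

### 1.3 Consequences

Theorem 2 of [1] concerns Gaussian channels and the functional
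$$F(P_{XU})=-h(X|U)+\sum_jc_jh(Y_j|U)+\operatorname{tr}(M\Sigma_{X|U}),\qquad M\succeq0,$$
minimized subject to $\Sigma_{X|U}:=\mathbb E\operatorname{Cov}(X|U)\preceq\Sigma$. It states that, when the noises are nondegenerate, the minimum is finite and is attained by a Gaussian $X$ with constant $U$.

**Corollary 3.** *Suppose the minimum is finite and attained in this way; degenerate noises are allowed. Choose coordinates in which the minimizer and its outputs are standard Gaussian. Then the channels form a datum with $k=d_1=1$, and every feasible $P_{XU}$ with $h(X|U)>-\infty$ satisfies*
$$F(P_{XU})-\min F\ge c_*\kappa\,\mathbb E\,H^2(P_{X|U},\mathcal G).$$
*For nondegenerate noises, $\mathcal J=0$ and $\kappa\ge1-\max_j\|B_j\|_{\rm op}^2>0$.*

Next is the functional inequality of [1, Theorem 1]. Let $\mathcal G_0$ consist of the $G\in\mathcal G$ whose mean lies in $\ker K$. Let $G_j$ be the law of $Y_j$ when $X\sim G$. Let $\kappa'$ be the minimum of $\kappa$ and the positive eigenvalues of $K$.

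**Corollary 4.** *Let $k=d_1=1$. There is a universal $c>0$ such that, for all probability densities $f_j$ with respect to $\gamma$,*
$$\int e^{\sum_jc_j\mathbb E[\log f_j(Y_j)|X=x]}\,d\gamma(x)\le\exp\Big(-\frac{c\,\kappa'}{1+\sum_jc_j}\inf_{G\in\mathcal G_0}\sum_jc_jH^2(f_j\gamma,G_j)\Big).$$

A datum is *geometric* if $k=d_1=1$, $K=0$ and $B_jB_j^*=I$. The left side above is then the classical Brascamp–Lieb integral of the Lebesgue densities of the $f_j\gamma$. Every extremizable classical datum is equivalent to a geometric one [17]. So, whenever all extremizers are Gaussian, Corollary 4 gives the theorem of [11] with explicit dependence on the datum. By Proposition 2, the constant for non-endpoint Young's inequality for nonnegative functions on $\mathbb R^n$ can be taken independent of $n$.

**Corollary 5 (entropy power inequality).** *Let $X,Y$ be independent random vectors in $\mathbb R^n$ with finite entropies, and let $0<\lambda<1$. Then*
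$$
\begin{aligned}
&h(\sqrt\lambda X+\sqrt{1-\lambda}\,Y)-\lambda h(X)-(1-\lambda)h(Y)\\
&\qquad\ge c_*\lambda(1-\lambda)\inf_{a,b,\Sigma}H^2\big(P_X\otimes P_Y,\ \mathcal N(a,\Sigma)\otimes\mathcal N(b,\Sigma)\big).
\end{aligned}
$$
*The constant is optimal up to a universal factor, for every $n$ and $\lambda$.*

**Theorem 6 (reverse inequality).** *Take a geometric datum and Lebesgue probability densities $f_j$ on $F_j$. Suppose that $\varphi\ge0$ is measurable and $\varphi(\sum_jc_jB_j^*y_j)\ge\prod_jf_j(y_j)^{c_j}$ for all $(y_j)$. Then, with a universal $c>0$,*
$$\log\int\varphi\ \ge\ c\,\tilde\kappa\,(\min_jc_j)\ \inf H^2\Big(\bigotimes_jf_j,\ \bigotimes_j\mathcal N(a_j,B_jSB_j^*)\Big),$$
*where the infimum is over $a_j\in F_j$ and positive definite $S\in I+\mathcal J$.*

Theorem 1 also contains the dimension-free logarithmic Sobolev stability of [16], up to the value of the constant. Take $k=d_1=1$ and one channel $B=\sqrt\rho\,I$ with weight $1/\rho$, so that $\kappa=1-\rho$. Then divide by $1-\rho$ and let $\rho\uparrow1$.

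We do not compute $c_*$. Our estimates give nothing for data with non-Gaussian optimizers or with no optimizers; for those, see [11, 12].

### 1.4 Method

We use the Föllmer process, as in [18, 14, 8]. The passage from a local to a global estimate along a flow goes back to Christ and is used in [16, 12]. The new ingredient is Theorem 7 below. It says, roughly, that a measure is close to a Gaussian if its Föllmer drift is nearly affine *conditionally on the endpoint*. Its proof borrows the good-$\lambda$ method of Burkholder and Gundy and Campanato's iteration over scales.

We use Nelson's hypercontractivity theorem in two forms. The Gaussian noise operator with correlation $\sqrt u$ is a contraction from $L^{1+u}(\gamma)$ to $L^2(\gamma)$. Polynomials $q$ of degree at most two satisfy $\|q\|_4\le3\|q\|_2$.

## 2. The Föllmer process and its residual

Let $\mu=f\gamma$ with $D(\mu)<\infty$. Let $(X_t)_{0\le t\le1}$ be the canonical process, with filtration $\mathcal F_t$. Let $\mathbb W$ be Wiener measure and $\mathbb P=f(X_1)\mathbb W$. Unlabelled expectations refer to $\mathbb P$. Put
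$$f_t(x)=\int f(x+\sqrt{1-t}\,z)\,d\gamma(z),\qquad \ell_t=\log f_t(X_t),$$
$$v_t=\nabla\log f_t(X_t),\qquad A_t=\int_0^t|v_r|^2dr.$$
Let $\mu_s$ be the law of $X_s/\sqrt s$. It is the Ornstein–Uhlenbeck image of $\mu$, that is, the law of $\sqrt sX_1+\sqrt{1-s}\,Z$. The following facts are standard; see [18].

* Under $\mathbb P$, $W_t=X_t-\int_0^tv_r\,dr$ is a Brownian motion, and $\ell_t=\int_0^tv_r\cdot dW_r+A_t/2$.
* The drift $v_t=\mathbb E[X_1-X_t\,|\,X_t]/(1-t)$ is a martingale with mean $\mathbb EX_1$. Its second moment is at most the Fisher information $I(\mu)$ relative to $\gamma$.
* $D(\mu_s)=\frac12\mathbb EA_s$.
* Under both $\mathbb P$ and $\mathbb W$, given $(X_r)_{r\ge u}$, the path on $[0,u]$ is a Brownian bridge.

For $s<1$, the measures $\mathbb P$ and $\mathbb W$ are equivalent on $\mathcal F_s$. The function
$$\eta(s):=H^2(\mu_s,\gamma)=H^2(\mathbb P|_{\mathcal F_s},\mathbb W|_{\mathcal F_s})$$
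is continuous and nondecreasing on $[0,1]$.

In Sections 2 and 3, $\mathcal J$ is *any* linear space of symmetric matrices closed under squaring, and $\mathcal G$ is given by (3). Such a space is closed under $NN'+N'N$, under $NN'N$, and under polynomials without constant term. Call $x\mapsto Sx+a$ a *symmetry* if $S\in I+\mathcal J$ is positive definite. Symmetries preserve $\mathcal G$, and each $G\in\mathcal G$ is mapped to $\gamma$ by a symmetry.

Define the *residual*
$$r(t,x)=\min_{b\in E,\ N\in\mathcal J}\mathbb E\big[|v_t-b-NX_t|^2\,\big|\,X_1=x\big],\qquad R_\mu(s)=\int_0^s\mathbb E\,r(t,X_1)\,dt .$$
We write $R=R_\mu$ when $\mu$ is clear. The minimizers are orthogonal projections, so they are measurable in $(t,x)$. Thus
$$v_t=b_t(X_1)+N_t(X_1)X_t+e_t,\qquad R(s)=\mathbb E\int_0^s|e_t|^2dt.\tag{4}$$
Translating $\mu$ by $a$ replaces $(X_t,v_t)$ by $(X_t+ta,v_t+a)$, so it leaves $R$ unchanged.

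**Theorem 7.** *Let $\mathcal C$ be a class of laws with finite $D$ that is stable under symmetries and under $\mu\mapsto\mu_s$. Let $\Psi:\mathcal C\to[0,\infty)$ be invariant under symmetries, and suppose that*
$$\Psi(\mu_s)\le\Psi(\mu)\quad\text{and}\quad R_\mu(1)\le\Psi(\mu)\qquad(\mu\in\mathcal C,\ 0<s\le1).$$
*Then $H^2(\mu,\mathcal G)\lesssim\Psi(\mu)$ for all $\mu\in\mathcal C$.*

We first record three elementary lemmas.

**Lemma 8 (restarting).** *Let $0\le a<b\le1$. Given $\mathcal F_a$, the process $(X_{a+(b-a)t}-X_a)/\sqrt{b-a}$ is the Föllmer process of a random law $\tilde\mu$. Its drift is $\sqrt{b-a}\,v_{a+(b-a)t}$, and*
$$\mathbb ER_{\tilde\mu}(s)\le R(a+(b-a)s)-R(a).$$

*Proof.* By the Markov property, $\tilde\mu$ has density $f_b(X_a+\sqrt{b-a}\,x)/f_a(X_a)$ with respect to $\gamma$. This gives the drift, and $\mathbb ED(\tilde\mu)=\frac12\mathbb E(A_b-A_a)<\infty$.

For $a<t<b$, the variables $X_t$ and $X_1$ are independent given $(\mathcal F_a,X_b)$. So the least error of an admissible affine approximation to $v_t$, given $(\mathcal F_a,X_b)$, is at most $\mathbb E[|e_t|^2\,|\,\mathcal F_a,X_b,X_1]$. Take expectations and integrate in $t$. ∎

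The next lemma is a form of the classical Hellinger-process estimates [19].

**Lemma 9.** *Let $P,Q$ be equivalent to $\mathbb W$ on $\mathcal F_s$, with drifts $v,w$. Put $V_t=\int_0^t|v-w|^2$. Then, on $\mathcal F_s$,*
$$H^2(P,Q)\asymp\mathbb E_P[1\wedge V_s]\asymp\mathbb E_Q[1\wedge V_s].$$

*Proof.* By symmetry it suffices to work under $P$. We have $L_t:=(dQ/dP|_{\mathcal F_t})^{1/2}=e^{-Z_t/2-V_t/4}$, where $Z$ is a local martingale with bracket $V$. Hence $dL=-\frac12L\,dZ-\frac18L\,dV$. Also $\mathbb E_PL_\tau^2=1$ for every stopping time $\tau\le s$. Localization therefore gives
$$H_\tau^2:=1-\mathbb E_PL_\tau=\tfrac12\mathbb E_P(L_\tau-1)^2=\tfrac18\mathbb E_P\int_0^\tau L\,dV\le H_s^2 .$$

Let $\tau$ be the first time that $|\log L|=1$, capped at $s$. Then
$$\mathbb E_P[1\wedge V_s]\le\mathbb E_PV_\tau+P(\tau<s)\lesssim H_s^2.$$

Conversely, let $\sigma$ be the first time that $V=1$, capped at $s$. Then $H_\sigma^2\le-\mathbb E_P\log L_\sigma=\frac14\mathbb E_P[1\wedge V_s]$. Since $L\le2+(L-1)^2$,
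$$H_s^2-H_\sigma^2\le\mathbb E_P[L_\sigma;\sigma<s]\le2P(\sigma<s)+2H_\sigma^2\lesssim\mathbb E_P[1\wedge V_s].\qquad∎$$

In particular, passing to the limit when $s=1$,
$$\eta(s)\asymp\mathbb E[1\wedge A_s]\asymp\mathbb E_{\mathbb W}[1\wedge A_s].\tag{5}$$

**Lemma 10.** *Let $G=g\gamma=\mathcal N(m,I+N)$ and $q_G(x)=\langle m,x\rangle+\frac12(\langle Nx,x\rangle-\operatorname{tr}N)$. If $H(G,\gamma)$ is below a universal threshold, then*
$$\|q_G\|_2^2\asymp H^2(G,\gamma),\qquad I(G)\lesssim H^2(G,\gamma),\qquad\|g-1-q_G\|_2\lesssim H^2(G,\gamma).$$

*Proof.* Write $q=q_G$, so that $\|q\|_2^2=|m|^2+\frac12|N|^2$. If $\nu_i$ are the eigenvalues of $N$, then
$$-\log(1-H^2(G,\gamma))=\tfrac14\langle(2I+N)^{-1}m,m\rangle+\tfrac12\sum_i\log\frac{2+\nu_i}{2\sqrt{1+\nu_i}}.$$
All terms are nonnegative, so each $\nu_i$ is small. The first claim follows. The second follows from $I(G)=|m|^2+\operatorname{tr}(N^2(I+N)^{-1})$. For the third, Gaussian integration gives
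$$\|g\|_2^2=\det(I-N^2)^{-1/2}e^{\langle(I-N)^{-1}m,m\rangle}=1+\|q\|_2^2+\langle Nm,m\rangle+O(\|q\|_2^4)$$
and $\langle g,q\rangle=\|q\|_2^2+\frac12\langle Nm,m\rangle$. Hence $\|g-1-q\|_2^2=O(\|q\|_2^4)$. ∎

## 3. Proof of Theorem 7

### 3.1 Gaussian approximation before the final time

**Lemma 11.** *Let $0<u<1$ and $1+\alpha=2/(1+u)$. Let $U$ and $\beta(X_1)$ take values in a separable Hilbert space, with $U$ measurable with respect to $\mathcal F_u$. For each Borel set $\mathcal B\subset E$ there is a deterministic $\bar U$ with*
$$\mathbb E_{\mathbb W}[1\wedge\|U-\bar U\|^2]\lesssim_u\mathbb E_{\mathbb W}[1\wedge\|U-\beta(X_1)\|^2;\ X_1\notin\mathcal B]+\gamma(\mathcal B)^{1+\alpha}.$$

*Proof.* All expectations here are under $\mathbb W$. The kernel $e^{-\|a-b\|^2}$ is positive definite. So there is a map $\Phi$ into the unit sphere of a Hilbert space with
$$\|\Phi(a)-\Phi(b)\|^2=2-2e^{-\|a-b\|^2}\asymp1\wedge\|a-b\|^2.$$
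Put $\Theta=\Phi(U)-\mathbb E\Phi(U)$ and $p=\mathbb W(X_1\in\mathcal B\,|\,\mathcal F_u)$. The Markov property and the Gaussian spectral gap give $\mathbb E\|\mathbb E[\Theta|X_1]\|^2\le u\,\mathbb E\|\Theta\|^2$.

Compare the best predictor $\mathbb E[\Theta|X_1]$ with the predictor $(\Phi(\beta(X_1))-\mathbb E\Phi(U))1_{X_1\notin\mathcal B}$. This gives
$$(1-u)\mathbb E\|\Theta\|^2\le\mathbb E\big[\|\Phi(U)-\Phi(\beta(X_1))\|^2;X_1\notin\mathcal B\big]+\mathbb E[p\|\Theta\|^2].$$
Since $\|\Theta\|\le2$, the last term is at most $\frac{1-u}2\mathbb E\|\Theta\|^2+4\,\mathbb W(p>\frac{1-u}2)$. Hypercontractivity gives $\mathbb Ep^2\le\gamma(\mathcal B)^{1+\alpha}$. So $\mathbb E\|\Theta\|^2$ satisfies the required bound.

Finally, $2\mathbb E\|\Theta\|^2=\mathbb E\|\Phi(U)-\Phi(U')\|^2$ for an independent copy $U'$. Take $\bar U$ to be a suitable value of $U'$. ∎

**Lemma 12.** *For each $s\in(0,1)$ there is $\alpha=\alpha(s)\in(0,1)$ such that, for every $\mu$, some $G\in\mathcal G$ satisfies*
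$$H^2(\mu_s,G)\lesssim_s\mathcal E:=R(s)+\eta(1)^{1+\alpha}.$$

*Proof.* Take $u=(1+s)/2$ and the corresponding $\alpha$ from Lemma 11. We may assume $0<\mathcal E\le1$. Let $\mathcal B=\{f<1/2\}$. Then $\gamma(\mathcal B)\lesssim\eta(1)$, and $\mathbb W\le2\mathbb P$ on $\{X_1\notin\mathcal B\}$.

*Step 1: the linear coefficient is nearly deterministic.* For $t\le s$ put $\sigma_t^2=t(u-t)/u$, so that $t\lesssim_s\sigma_t^2$. Let $\hat N_t$ be the orthogonal projection onto $\mathcal J$ of
$$\sigma_t^{-2}\,\mathbb E\big[v_t\otimes(X_t-\tfrac tuX_u)\,\big|\,X_u\big].$$
Given $(X_u,X_1)$, the vector $X_t-\frac tuX_u$ has law $\mathcal N(0,\sigma_t^2I)$. Bessel's inequality and (4) give
$$\sigma_t^2|\hat N_t|^2\le\mathbb E[|v_t|^2\,|\,X_u],\qquad\sigma_t^2|\hat N_t-N_t(X_1)|^2\le\mathbb E[|e_t|^2\,|\,X_u,X_1].$$
Thus $\hat N$ is an $\mathcal F_u$-measurable element of $L^2([0,s],t\,dt;\mathcal J)$, and $\mathbb E\|\hat N-N(X_1)\|^2\lesssim_sR(s)$. Lemma 11 and the triangle inequality give a deterministic $\bar N$ in this space with
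$$\mathbb E_{\mathbb W}[1\wedge\|N(X_1)-\bar N\|^2;\ X_1\notin\mathcal B]\lesssim_s\mathcal E.\tag{6}$$

*Step 2: so is the constant coefficient.* In $L^2([0,s],dt;E)$ put
$$U_t=v_t-\bar N_tX_t,\qquad\beta_t(x)=b_t(x)+t(N_t(x)-\bar N_t)x.$$
Then $U_t-\beta_t(X_1)=e_t+(N_t(X_1)-\bar N_t)(X_t-tX_1)$. Hence
$$\mathbb E[\|U-\beta(X_1)\|^2\,|\,X_1]\le2\int_0^sr(t,X_1)\,dt+2\|N(X_1)-\bar N\|^2.$$
Apply Jensen's inequality to the concave function $1\wedge\cdot$, then (6), then Lemma 11. We obtain a deterministic $\bar b$ such that $w_t=\bar b_t+\bar N_tX_t$ satisfies
$$\mathbb E_{\mathbb W}\Big[1\wedge\int_0^s|v_t-w_t|^2dt\Big]\lesssim_s\mathcal E.\tag{7}$$
By density, we may take $\bar b$ and $\bar N$ continuous on $[0,s]$.

*Step 3: the Gaussian.* Let $\mathbb Q$ be the law on $\mathcal F_s$ of the solution of $dX_t=w_t\,dt+dW_t$, $X_0=0$. It is Gaussian and equivalent to $\mathbb W$. Write $\operatorname{Cov}_{\mathbb Q}X_t=tI+C_t$. Then
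$$C_t'=2t\bar N_t+\bar N_tC_t+C_t\bar N_t,\qquad C_0=0,$$
so $C_t\in\mathcal J$. Hence the $\mathbb Q$-law $G$ of $X_s/\sqrt s$ belongs to $\mathcal G$.

Put $V=\int_0^s|w_t|^2dt$ and $\Lambda=\log(d\mathbb Q/d\mathbb W)=\int_0^sw\cdot dW+V/2$. By Lemma 9 and (7),
$$H^2(\mu_s,G)\lesssim\mathbb E_{\mathbb Q}\Big[1\wedge\int_0^s|v-w|^2\Big]\lesssim_s\mathcal E+\mathbb Q(\Lambda>1).$$
Under $\mathbb Q$, $V$ is the squared norm of a Gaussian element of a Hilbert space, so $\mathbb E_{\mathbb Q}V^2\le3(\mathbb E_{\mathbb Q}V)^2$. The Burkholder–Davis–Gundy (BDG) inequality for fourth moments then gives
$$\mathbb Q(\Lambda>1)\lesssim(1\wedge\mathbb E_{\mathbb Q}V)^2.$$
By the Paley–Zygmund inequality, Lemma 9, (5) and (7),
$$1\wedge\mathbb E_{\mathbb Q}V\lesssim\mathbb E_{\mathbb Q}[1\wedge V]\lesssim\mathbb E_{\mathbb W}[1\wedge V]\lesssim_s\eta(1)+\mathcal E.$$
Since $(\eta(1)+\mathcal E)^2\lesssim\mathcal E$, the lemma follows. ∎

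### 3.2 The distance cannot grow suddenly

**Lemma 13.** *For $0<s<u<1$, we have $\eta(u)\lesssim_{s,u}\eta(s)+R(u)$.*

*Proof.* *Step 1: a reverse Poincaré inequality.* Let $\phi\in W^{1,2}(\gamma)$, and let $q$ be a polynomial of degree at most two. Put $\rho=\|\nabla(\phi-q)\|_2$ and $m=\int(1\wedge\phi^2)\,d\gamma$. We claim that
$$m\le c_0:=1/400\quad\Longrightarrow\quad\|\nabla\phi\|_2^2\lesssim\rho^2+m.\tag{8}$$

Adjust the constant term of $q$ so that $\|\phi-q\|_2\le\rho$, using the Poincaré inequality. Since $\|\nabla q\|_2^2\le2\|q\|_2^2$, the claim is clear if $\|q\|_2\le100\rho$. Otherwise, the Paley–Zygmund and Chebyshev inequalities give
$$\gamma(|q|\ge\tfrac12\|q\|_2)\ge\tfrac1{144},\qquad\gamma(|\phi-q|>\tfrac14\|q\|_2)\le\tfrac{16}{10^4}.$$
So $m\ge\frac1{200}\big(1\wedge\frac1{16}\|q\|_2^2\big)$. As $m\le c_0$, this forces $\|q\|_2^2\le3200\,m$, which proves (8).

Now put $m(t,x)=\mathbb E[1\wedge\ell_t^2\,|\,X_1=x]$. This is continuous on $[s,u]\times E$, and
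$$\mathbb Em(t,X_1)\lesssim\mathbb E(e^{-\ell_t/2}-1)^2=2\eta(t).$$
Apply (8) to $\phi(z)=\log f_t(tx+\sqrt{t(1-t)}\,z)$. The affine field in (4) is the gradient of a quadratic, because $N_t(x)$ is symmetric. For $t\in[s,u]$ we obtain
$$m(t,x)\le c_0\quad\Longrightarrow\quad\mathbb E[|v_t|^2\,|\,X_1=x]\lesssim_{s,u}r(t,x)+m(t,x).\tag{9}$$

*Step 2: a good-$\lambda$ argument.* Fix $T\in[s,u]$. Let $\Omega_0$ be the event that $m(t,X_1)\ge c_0$ for some $t\in[s,T]$. On $\Omega_0$, let $\tau$ be the first such time; elsewhere let $\tau=T$. Both $\Omega_0$ and $\tau$ are determined by $X_1$. We do not need $\tau$ to be a stopping time.

Conditioning on $X_1$ and using (5) and (9),
$$\mathbb E[1\wedge A_\tau]\le\mathbb E[1\wedge A_s]+\mathbb E[A_\tau-A_s]\lesssim_{s,u}\eta(s)+R(u)+\int_s^T\eta(t)\,dt.\tag{10}$$
Conditioning on $X_1$ again,
$$c_0\mathbb P(\Omega_0)\le\mathbb E[1\wedge\ell_\tau^2;\Omega_0]\le\tfrac{c_0}2\mathbb P(\Omega_0)+\mathbb P(\ell_\tau^2>c_0/2).$$

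For $\varepsilon\in(0,1)$, let $\sigma$ be the first time that $A=\varepsilon$, capped at $T$. This is a stopping time, and $\tau\le\sigma$ on $\{A_\tau<\varepsilon\}$. By BDG,
$$\mathbb E\sup_{t\le\sigma}\ell_t^4\lesssim\mathbb EA_\sigma^2\le\varepsilon\,\mathbb E[1\wedge A_T].$$
Therefore
$$\mathbb P(\Omega_0)\lesssim\mathbb P(\ell_\tau^2>c_0/2)\lesssim\varepsilon^{-1}\mathbb E[1\wedge A_\tau]+\varepsilon\,\mathbb E[1\wedge A_T].$$
We also have $\mathbb E[1\wedge A_T]\le\mathbb E[1\wedge A_\tau]+\mathbb P(\Omega_0)$. A small universal $\varepsilon$ now gives
$$\eta(T)\lesssim\mathbb E[1\wedge A_T]\lesssim\mathbb E[1\wedge A_\tau].$$
Combine this with (10) and apply Gronwall's inequality. ∎

### 3.3 Summing over small scales

**Lemma 14.** *There is a universal $s_0\in(0,1)$ such that $\eta(1)\lesssim\eta(s_0)+R(1)$ for every $\mu$.*

*Proof.* For $\theta\in(0,1/2]$, put $t_n=1-\theta^n$ and $a_n=1\wedge(A_{t_{n+1}}-A_{t_n})$.

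*Step 1: decay over one scale.* We find universal $\theta,\varepsilon_0,C$ such that, for every $\mu$,
$$\mathbb Ea_0\le\varepsilon_0\quad\Longrightarrow\quad\mathbb Ea_1\le\tfrac12\mathbb Ea_0+CR(t_3).\tag{11}$$
By taking $C\ge1/\varepsilon_0$, we may assume $R(t_3)\le\varepsilon_0$. Lemma 13 and (5) give
$$\eta(t_3)\lesssim_\theta\mathbb Ea_0+R(t_3)\le2\varepsilon_0.$$
Apply Lemma 12 to $\mu_{t_3}$ with $s=t_2/t_3$, using Lemma 8 to bound its residual. We obtain a Gaussian $G=g\gamma$ with
$$\zeta:=H^2(\mu_{t_2},G)\lesssim_\theta R(t_3)+\varepsilon_0^\alpha\,\mathbb Ea_0,\tag{12}$$
where $\alpha>0$ depends only on $\theta$. In particular $H^2(G,\gamma)\lesssim_\theta\varepsilon_0$. So Lemma 10 applies once $\varepsilon_0$ is small in terms of $\theta$.

Let $\mathbb Q=g(X_{t_2}/\sqrt{t_2})\mathbb W$ on $\mathcal F_{t_2}$, with drift $w$. Its squared Hellinger distance from $\mathbb P|_{\mathcal F_{t_2}}$ is $\zeta$. Moreover,
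$$\mathbb E_{\mathbb Q}|w_t|^2\le I(G)/t_2\lesssim H^2(G,\gamma)\lesssim\zeta+\eta(t_2)\lesssim\zeta+\mathbb Ea_0+\mathbb Ea_1.$$
Any $\mathcal F_{t_2}$-measurable $\xi\in[0,1]$ satisfies $\mathbb E\xi\le2\mathbb E_{\mathbb Q}\xi+4\zeta$. Together with Lemma 9 and $t_2-t_1\le\theta$, this gives
$$\mathbb Ea_1\le2\mathbb E\Big[1\wedge\int_0^{t_2}|v-w|^2\Big]+2\mathbb E\Big[1\wedge\int_{t_1}^{t_2}|w|^2\Big]\le C_1\zeta+C_1\theta(\mathbb Ea_0+\mathbb Ea_1).$$
The constant $C_1$ does not depend on $\theta$. Fix $\theta$ with $C_1\theta\le1/5$, so that $\mathbb Ea_1\le\frac14\mathbb Ea_0+2C_1\zeta$. Then (12) gives (11) for small enough $\varepsilon_0$.

*Step 2: iteration.* Let $\nu$ be the first $n\ge0$ with $\mathbb E[a_n|\mathcal F_{t_n}]>\varepsilon_0$, or $\infty$ if there is none. Put $x_n=\mathbb E[a_n;\ n\le\nu]$.

On the event $\{\nu>n\}\in\mathcal F_{t_n}$, apply (11) to the process restarted on $[t_n,1]$. Since $t_n+(1-t_n)t_i=t_{n+i}$, Lemma 8 gives
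$$x_{n+1}\le\tfrac12x_n+C\big(R(t_{n+3})-R(t_n)\big).$$
Hence $\sum_nx_n\le2x_0+6CR(1)$. Also $\varepsilon_0\mathbb P(\nu=n)\le x_n$. Therefore
$$\mathbb E[1\wedge A_1]\le\mathbb P(\nu<\infty)+\sum_nx_n\lesssim x_0+R(1).$$
By (5), this is the claim with $s_0=t_1$. ∎

### 3.4 Completion of the proof

*The local estimate.* We show that there is a universal $\eta_0\in(0,1)$ such that
$$H^2(\mu,\mathcal G)\le\eta_0\quad\Longrightarrow\quad H^2(\mu,\mathcal G)\lesssim\Psi(\mu).\tag{13}$$

A nearest element of $\mathcal G$ exists. Indeed, the square root of a Gaussian Lebesgue density tends weakly to zero in $L^2$ when its parameters leave every compact subset of $\{(m,\Sigma):\Sigma\succ0\}$. Its Hellinger distance to $\mu$ then tends to $1$.

After applying a symmetry, we may assume that $\gamma$ is nearest. Write $\eta=\eta(1)$. It suffices to show $\eta\lesssim R(1)$, so we may assume $R(1)\le\eta$.

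Put $\psi=\sqrt f-1$, so that $\|\psi\|_2^2=2\eta$. The first-order condition at the nearest point says that $\psi$ is orthogonal to
$$\mathcal T=\{\langle m,x\rangle+\tfrac12(\langle Nx,x\rangle-\operatorname{tr}N):\ m\in E,\ N\in\mathcal J\}.$$
Let $\mathsf U$ be the Gaussian noise operator with correlation $\sqrt{s_0}$. It is self-adjoint and preserves $\mathcal T$, so $\mathsf U\psi\perp\mathcal T$. The density of $\mu_{s_0}$ is
$$\mathsf Uf=1+2\mathsf U\psi+\mathsf U(\psi^2).$$

Lemma 12 gives $G=g\gamma\in\mathcal G$ with
$$H^2(\mu_{s_0},G)\lesssim\mathcal E:=R(1)+\eta^{1+\alpha}\le2\eta.$$
Thus $H^2(G,\gamma)\lesssim\eta$, and Lemma 10 applies if $\eta_0$ is small. Put $q=q_G\in\mathcal T$ and $\xi=q-2\mathsf U\psi$. Then $\|\xi\|_2\lesssim\sqrt\eta$, and
$$\|\xi\|_1\le\|g-1-q\|_1+\|g-\mathsf Uf\|_1+\|\psi\|_2^2\lesssim\eta+\sqrt{\mathcal E}\lesssim\sqrt{\mathcal E}.$$
Orthogonality, Hölder's inequality and hypercontractivity give
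$$\|q\|_2^2=\langle\xi,q\rangle\le\|\xi\|_{4/3}\|q\|_4\le3\|\xi\|_1^{1/2}\|\xi\|_2^{1/2}\|q\|_2.$$
Hence $H^2(G,\gamma)\lesssim\sqrt{\mathcal E\eta}$. By Lemma 14,
$$\eta\lesssim\eta(s_0)+R(1)\lesssim\mathcal E+\sqrt{\mathcal E\eta}.$$
It follows that $\eta\lesssim R(1)+\eta^{1+\alpha}$. For small $\eta_0$ the last term can be absorbed, which proves (13).

*The global estimate.* The path $s\mapsto\mu_s$ is continuous in total variation on $[0,1]$, with $\mu_0=\gamma$. If $H^2(\mu,\mathcal G)>\eta_0$, then $H^2(\mu_s,\mathcal G)=\eta_0$ for some $s$. By (13), $\eta_0\lesssim\Psi(\mu_s)\le\Psi(\mu)$. Since $H^2\le1$, Theorem 7 follows. ∎

## 4. Proofs of Theorem 1 and Proposition 2

### 4.1 Symmetries

By (2), a symmetric block-diagonal matrix $N$ satisfies
$$Q_2(N)=\operatorname{tr}(KN^2)+\sum_jc_j\big|M_j^{1/2}N(I-M_j)^{1/2}\big|^2.$$
So $N\in\mathcal J$ exactly when $KN=0$ and $M_jN=M_jNM_j$ for all $j$. Taking adjoints shows that this is equivalent to
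$$KN=0,\qquad M_jN=NM_j,\qquad M_j(I-M_j)N=0\quad\text{for all }j.$$
In particular, $\mathcal J$ is closed under squaring.

We check that $\delta$ is invariant under symmetries. Translations are clear. By the singular value decomposition, $\delta$ depends on $B_j$ only through $M_j$, so we may take $B_j=M_j^{1/2}$.

A positive definite $S\in I+\mathcal J$ commutes with $M_j$. It is the identity on the eigenspaces of $M_j$ with eigenvalue in $(0,1)$. So replacing $X$ by $SX$ replaces $Y_j$ by $\exp(M_j\log S)Y_j$. The entropy terms in (1) change by
$$\sum_jc_j\operatorname{tr}(M_j\log S)-\sum_id_i\operatorname{tr}(\pi_i\log S)=-\operatorname{tr}(K\log S)=0.$$
The covariance term is unchanged because $SKS=K$. This proves the invariance. Since $\delta(\gamma)=0$, it also shows that $\delta=0$ on $\mathcal G$.

### 4.2 The deficit controls the residual

We may assume that $\mu$ is centered. Let $W^j$ be a Brownian motion in $F_j$ independent of $(X_t)$. Then
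$$Y_{j,t}=B_jX_t+(I-B_jB_j^*)^{1/2}W^j_t$$
equals $tY_{j,1}$ plus an independent Brownian bridge. So it is the Föllmer process of $Y_j$, and its drift is $\mathbb E[B_jv_t\,|\,Y_{j,t}]$. Hence $2\delta(\mu_s)=\int_0^s\Delta(t)\,dt$, where
$$\Delta(t)=\sum_id_i\mathbb E|\pi_iv_t|^2-\sum_jc_j\mathbb E\big|\mathbb E[B_jv_t|Y_{j,t}]\big|^2 .$$
The blocks of $v_t$ are independent and centered. Therefore
$$\Delta(t)=\mathbb E\langle Kv_t,v_t\rangle+\sum_jc_j\mathbb E\big|B_jv_t-\mathbb E[B_jv_t|Y_{j,t}]\big|^2.\tag{14}$$

The last terms can only decrease if we also condition on $(X_1,W_1^j)$. Write $X_t=tX_1+\sqrt{t(1-t)}\,Z$. Given the endpoints, observing $Y_{j,t}$ is the same as observing $B_jZ+(I-B_jB_j^*)^{1/2}Z'$, where $Z,Z'$ are independent standard Gaussians.

For fixed $X_1$, expand $v_t$ in normalized Hermite polynomials of $Z$. Let $T_p\in E^{\otimes p}$ be the coefficient of degree $p-1$, so that $\mathbb E[|v_t|^2|X_1]=\sum_{p\ge1}|T_p|^2$. As a function of $Z$, the field $v_t$ is the gradient of a sum of functions of single blocks. Hence each $T_p$ is symmetric and block-diagonal, and
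$$r(t,X_1)=\operatorname{dist}(T_2,\mathcal J)^2+\sum_{p\ge3}|T_p|^2.$$

By Mehler's formula, the conditional expectation applies $B_j$ to each Hermite index. So (14) and (2) give
$$\Delta(t)\ge\mathbb E\Big[\langle KT_1,T_1\rangle+\sum_{p\ge2}Q_p(T_p)\Big].$$
By definition, $Q_2(T_2)\ge\kappa\operatorname{dist}(T_2,\mathcal J)^2$. For $p\ge3$ we have $|B_j^{\otimes p}T_p|\le|(B_j^{\otimes3}\otimes I)T_p|$. Fixing the last $p-3$ indices of $T_p$ leaves a symmetric block-diagonal 3-tensor. Summing over those indices gives $Q_p(T_p)\ge\kappa|T_p|^2$.

Thus $\Delta(t)\ge\kappa\,\mathbb Er(t,X_1)\ge0$, and so
$$\delta(\mu_s)\le\delta(\mu),\qquad2\delta(\mu)\ge\kappa R_\mu(1).$$
If $\kappa=0$, this already proves the inequality in Theorem 1. Otherwise, apply Theorem 7 to product laws, with $\Psi=2\delta/\kappa$.

### 4.3 Sharpness

Let $u=\sum_iu_i(x^i)$, where each $u_i$ is bounded and orthogonal in $L^2(\gamma)$ to affine functions. Put $\mu^\varepsilon=\prod_i(1+\varepsilon u_i)\,\gamma$. Taylor expansion gives
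$$\delta(\mu^\varepsilon)=\frac{\varepsilon^2}2\Big(\sum_id_i\|u_i\|_2^2-\sum_jc_j\big\|\mathbb E_\gamma[u(X)|Y_j]\big\|_2^2\Big)+o(\varepsilon^2).$$
By Lemma 10, a nearest $G=g\gamma\in\mathcal G$ has parameters $O(\varepsilon)$. Hence $\sqrt g=1+q_G/2+o(\varepsilon)$ in $L^2(\gamma)$, and
$$H^2(\mu^\varepsilon,\mathcal G)=\frac{\varepsilon^2}8\operatorname{dist}(u,\mathcal T)^2+o(\varepsilon^2).$$

Now let $u$ approach, in $L^2$, the normalized Hermite polynomial of a unit eigentensor that defines $\kappa$. The expression in parentheses tends to $\kappa$, and $\operatorname{dist}(u,\mathcal T)\to1$. So the ratio $\delta/H^2$ comes arbitrarily close to $4\kappa$. This completes the proof of Theorem 1. The same examples show that $H^2$ cannot be replaced by a smaller power of $H$. ∎

### 4.4 Proof of Proposition 2

Tensoring the datum with $I_n$ tensors the operators of $Q_2$ and $Q_3$ with identity operators. This leaves their eigenvalues, and hence $\tilde\kappa$, unchanged.

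If $\tilde\kappa>0$, then $\kappa>0$. If $\kappa>0$, Theorem 1 shows that $\delta$ vanishes only on $\mathcal G$. It remains to find a non-Gaussian optimizer when $\tilde\kappa=0$.

Suppose $Q_3(T)=0$ with $T\ne0$ block-diagonal. For $a\ne b$ we have $M_j^{(a)}-M_j^{\otimes3}\succeq M_j^{(a)}(I-M_j^{(b)})\succeq0$. So (2) gives
$$K^{(a)}T=0,\qquad P^{(a)}T=P^{(a)}P^{(b)}T\qquad(a\ne b,\ P\in\{M_j\}\cup\{\pi_i\}).$$
Let $\mathcal K\ne0$ be the space of all tensors satisfying these relations. On $\mathcal K$, the action of $P^{(a)}$ does not depend on $a$. Each relation involves at most two indices, so acting on the remaining index shows that $\mathcal K$ is invariant. Acting on distinct indices shows that these operators are commuting projections on $\mathcal K$.

Take a common eigentensor, and fix two of its indices so as to get a nonzero vector. After normalizing, we have a unit vector $e$ in some $E_i$ with $Ke=0$ and $M_je\in\{0,e\}$ for all $j$.

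Starting from $\gamma$, replace the coordinate along $e$ by an independent centered non-Gaussian variable $\xi$ with $D(\xi)<\infty$. The resulting law has deficit $\langle Ke,e\rangle D(\xi)=0$. ∎

## 5. Proofs of the corollaries

**Corollary 3.** In the chosen coordinates the channels have the form given in Section 1.2. Put $K=I-\sum_jc_jM_j$ and $\Lambda=\frac12K-M$. On Gaussian inputs, the gradient of $F$ with respect to the covariance at $I$ is $-\Lambda$. Minimality gives
$$\operatorname{tr}\Lambda(S-I)\le0\quad\text{for all symmetric }S\preceq\Sigma.$$
Taking $S=I-ee^*$ shows that $\Lambda\succeq0$, hence $K\succeq0$. By (1),
$$F(P_{XU})-\min F=\mathbb E\,\delta(P_{X|U})-\operatorname{tr}\Lambda(\Sigma_{X|U}-I)\ge\mathbb E\,\delta(P_{X|U}).$$
Now apply Theorem 1. If $\|M_j\|_{\rm op}\le\rho<1$ for all $j$, then
$$\sum_jc_jM_j^{\otimes p}\preceq\rho\sum_jc_jM_j^{(1)}\preceq\rho I\qquad(p\ge2).$$
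This gives $\mathcal J=0$ and $\kappa\ge1-\rho$. ∎

**Corollary 4.** Consider the uncentered deficit
$$\bar\delta(\mu)=D(X)-\sum_jc_jD(Y_j)=\delta(\mu)+\tfrac12\langle K\mathbb EX,\mathbb EX\rangle\ge0.$$
Let $\Pi$ be the projection onto the range of $K$. Adding the noiseless channel $\Pi$ with weight $\kappa'$ gives another datum. Hence $\bar\delta(\mu)\ge\kappa'D(\Pi X)$.

For $G=\mathcal N(m,I+N)\in\mathcal G$, let $G'=\mathcal N(m-\Pi m,I+N)\in\mathcal G_0$. Since $N\Pi=0$,
$$H(G,G')=H(\Pi_\#G,\gamma)\le H(G,\mu)+H(\Pi_\#\mu,\gamma).$$
Relative entropy dominates $H^2$, so Theorem 1 gives $\kappa'H^2(\mu,\mathcal G_0)\lesssim\bar\delta(\mu)$.

By truncation and Fatou's lemma, we may assume that each $\log f_j$ is bounded. Let $\mathcal I$ be the integral in the statement, and let $\mu$ be the probability measure obtained by normalizing its integrand. The computation behind [1, Theorem 1] gives the identity
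$$-\log\mathcal I=\bar\delta(\mu)+\sum_jc_jD(P_{Y_j}\|f_j\gamma).$$
For any $G$, the triangle inequality and data processing give
$$H^2(f_j\gamma,G_j)\le2D(P_{Y_j}\|f_j\gamma)+2H^2(\mu,G).$$
Sum with weights $c_j$, take the infimum over $\mathcal G_0$, and use $\kappa'\le1$. ∎

**Corollary 5.** Write $\bar\lambda=1-\lambda$. Take $E=\mathbb R^n\oplus\mathbb R^n$, $(d_1,d_2)=(\lambda,\bar\lambda)$, and the single map $B(x,y)=\sqrt\lambda\,x+\sqrt{\bar\lambda}\,y$ with weight $1$. Then $K=0$ and
$$Q_2(N)=\lambda\bar\lambda\,|N^1-N^2|^2,\qquad Q_3(T)=\lambda\bar\lambda\Big(|T|^2+\big|\sqrt\lambda\,T^1-\sqrt{\bar\lambda}\,T^2\big|^2\Big).$$
So $\mathcal J=\{N\oplus N\}$ and $\kappa=\lambda\bar\lambda$. Theorem 1 gives the result when second moments are finite, and it gives the optimality.

In general, let $S=\sqrt\lambda X+\sqrt{\bar\lambda}Y$. By Jensen's inequality, $h(S)$ exists in $(-\infty,\infty]$. Split the probability space into four events according to whether $|X|\le L$ and whether $|Y|\le L$. Let $\Omega_L$ be the event on which both bounds hold. On each event, $X$ and $Y$ remain independent. Concavity gives
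$$h(S)\ge\sum_\Omega\Pr(\Omega)\,h(S|\Omega).$$
For each of the three other events, $h(S|\Omega)\ge h(\sqrt\lambda X|\Omega)$. Since $h(X)$ is finite, $\Pr(\Omega)\,h(\sqrt\lambda X|\Omega)\to0$ as $L\to\infty$. Hence $\limsup_Lh(S|\Omega_L)\le h(S)$.

The laws of $X$ and $Y$ given $\Omega_L$ converge in total variation, and their entropies converge. Apply the result to these laws and let $L\to\infty$. ∎

## 6. Proof of Theorem 6

We couple Föllmer processes through a single Brownian motion, as in [18, 5], and keep track of the error. We may assume $\tilde\kappa>0$.

**Setup.** Work on $\bigoplus_jF_j$ with
$$\mathcal J'=\Big\{\bigoplus_jB_jNB_j^*:\ N\in\mathcal J\Big\}.$$
Each $N\in\mathcal J$ commutes with the projections $M_j$, so $\mathcal J'$ is closed under squaring. For $S\in I+\mathcal J$ we have $S=\sum_jc_jB_j^*(B_jSB_j^*)B_j$. So $S\succ0$ exactly when all $B_jSB_j^*\succ0$. Thus the family (3) for $\mathcal J'$ is the one in the theorem.

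Let $\mathcal C$ consist of the products $\mu=\bigotimes_j\mu^j$ with finite $D$ in which each factor is a compactly supported law convolved with a possibly degenerate Gaussian. This class is stable under symmetries and under $\mu\mapsto\mu_s$. Its members have bounded posterior covariances $\operatorname{Cov}(X_1|X_t)$. So their Föllmer drifts are Lipschitz in space, uniformly for $t$ bounded away from $1$.

Put $Ly=\sum_jc_jB_j^*y_j$ and
$$\omega(y)=\sum_jc_j|y_j|^2-|Ly|^2=\sum_jc_j|y_j-B_jLy|^2.$$
This quadratic form is nonnegative and vanishes on vectors of the form $(B_jx)_j$. For a coupling $Y=(Y^j)$ of the $\mu^j$, define
$$\Phi(Y)=h(LY)-\sum_jc_jh(Y^j)=\sum_jc_jD(Y^j)-D(LY)-\tfrac12\mathbb E\omega(Y).$$
Let $\delta'(\mu)$ be the supremum of $\Phi$ over couplings.

**Invariance.** The functional $\delta'$ is invariant under translations. Replacing $Y^j$ by $B_jSB_j^*Y^j$ replaces $LY$ by $SLY$. Since
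$$\log\det S=\sum_jc_j\operatorname{tr}(M_j\log S)=\sum_jc_j\log\det(B_jSB_j^*),$$
$\delta'$ is invariant under all symmetries.

**Monotonicity.** Let $Y_s/\sqrt s$ be any coupling of the $\mu_s^j$. Let $W$ be an independent Brownian motion in $E$. On $[s,1]$, solve
$$dY_t^j=B_j\,dW_t+v_t^j\,dt,$$
where $v^j_t$ is the Föllmer drift of $\mu^j$ evaluated at $Y^j_t$. Then $Y_1$ is a coupling of the $\mu^j$, and $d(LY_t)=dW_t+Lv_t\,dt$.

Brownian motion with an adapted drift $u$ has relative entropy at most $\frac12\mathbb E\int|u|^2$ with respect to Wiener measure [18]. With the chain rule, this gives
$$D(LY_1)\le D(LY_s/\sqrt s)+\tfrac12\mathbb E\int_s^1|Lv_t|^2dt.$$
For each marginal, $D(\mu^j)=D(\mu_s^j)+\frac12\mathbb E\int_s^1|v_t^j|^2dt$. Hence
$$\Phi(Y_1)\ge\Phi(Y_s/\sqrt s)+\tfrac12\mathbb E\Big[\frac{\omega(Y_s)}s+\int_s^1\omega(v_t)\,dt-\omega\Big(Y_s+\int_s^1v_t\,dt\Big)\Big].$$
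The bracket is nonnegative by convexity of $\omega$. Therefore $\delta'(\mu_s)\le\delta'(\mu)$.

**The residual.** The same construction started from $Y_0=0$ gives
$$2\delta'(\mu)\ge\mathbb E\Big[\int_0^1\omega(v_t)\,dt-\omega\Big(\int_0^1v_t\,dt\Big)\Big].$$
We have $dv_t^j=\Gamma_t^jB_j\,dW_t$, where the symmetric matrix $\Gamma_t^j$ is the spatial derivative of the $j$-th drift. By Itô's isometry,
$$2\delta'(\mu)\ge\int_0^1t(1-t)\,\mathbb E\Big[\sum_jc_j|\Gamma_t^j|^2-\Big|\sum_jc_jB_j^*\Gamma_t^jB_j\Big|^2\Big]dt.\tag{15}$$

Give $\bigoplus_jF_j^{\otimes p}$ the norm $\|U\|_c^2=\sum_jc_j|U^j|^2$, and let $V_pT=(B_j^{\otimes p}T)_j$. The operator of $Q_p$ is $I-V_p^*V_p$. The bracket in (15) is $\|\Gamma_t\|_c^2-|V_2^*\Gamma_t|^2$. Its expectation is the sum of a mean part and a fluctuation part.

* *The mean.* The operators $V_2V_2^*$ and $V_2^*V_2$ have the same nonzero spectrum. On symmetric matrices, the eigenspace of $V_2V_2^*$ for the eigenvalue $1$ is $V_2\mathcal J=\mathcal J'$. So the mean contributes at least $\tilde\kappa\|\mathbb E\Gamma_t-N_t\|_c^2$ for some deterministic $N_t\in\mathcal J'$.

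* *The fluctuation.* The process $Y^j$ is adapted to $B_jW$. Martingale representation gives $\Gamma_t^j-\mathbb E\Gamma_t^j=\int_0^tU_r^j\,B_jdW_r$ with $U_r^j\in F_j^{\otimes3}$. So the fluctuation contributes
$$\int_0^t\mathbb E\big[\|U_r\|_c^2-|V_3^*U_r|^2\big]dr\ge\tilde\kappa\,\mathbb E\|\Gamma_t-\mathbb E\Gamma_t\|_c^2.$$

The expectation in (15) is therefore at least
$$\tilde\kappa\,(\min_jc_j)\sum_j\mathbb E|\Gamma_t^j-N_t^j|^2.$$
This quantity depends only on the marginal processes. For the Föllmer process of the product $\mu$, the Gaussian Poincaré inequality, applied conditionally on the endpoint, gives
$$\mathbb Er(t,X_1)\le t(1-t)\sum_j\mathbb E|\Gamma_t^j-N_t^j|^2.$$
Thus $2\delta'(\mu)\ge\tilde\kappa(\min_jc_j)R_\mu(1)$. Theorem 7 now bounds $\delta'(\mu)$ from below by the right side of Theorem 6.

**The functional form.** By truncating and renormalizing, we may assume that the $f_j$ are bounded and compactly supported. Then $\mu=\bigotimes_jf_j\in\mathcal C$. For every coupling with $h(LY)>-\infty$, the Gibbs inequality and the hypothesis on $\varphi$ give
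$$\log\int\varphi\ge h(LY)+\mathbb E\log\varphi(LY)\ge h(LY)-\sum_jc_jh(Y^j).$$
Hence $\log\int\varphi\ge\delta'(\mu)$. ∎

## References

1. J. Liu, T. Courtade, P. Cuff, S. Verdú, *Brascamp–Lieb inequality and its reverse: an information theoretic view*, ISIT 2016, arXiv:1605.02818.
2. E. Carlen, D. Cordero-Erausquin, *Subadditivity of the entropy and its relation to Brascamp–Lieb type inequalities*, Geom. Funct. Anal. 19 (2009).
3. F. Barthe, *On a reverse form of the Brascamp–Lieb inequality*, Invent. Math. 134 (1998).
4. J. Liu, T. Courtade, P. Cuff, S. Verdú, *A forward-reverse Brascamp–Lieb inequality: entropic duality and Gaussian optimality*, Entropy 20 (2018).
5. T. Courtade, J. Liu, *Euclidean forward-reverse Brascamp–Lieb inequalities: finiteness, structure and extremals*, arXiv:1907.12723.
6. V. Anantharam, V. Jog, C. Nair, *Unifying the Brascamp–Lieb inequality and the entropy power inequality*, IEEE Trans. Inform. Theory 68 (2022).
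7. S. Valdimarsson, *Optimisers for the Brascamp–Lieb inequality*, Israel J. Math. 168 (2008).
8. E. Aras, T. Courtade, A. Zhang, *Equality cases in the Anantharam–Jog–Nair inequality*, arXiv:2206.11809.
9. M. Christ, *Near-extremizers of Young's inequality for Euclidean groups*, Rev. Mat. Iberoam. 35 (2019).
10. J. Bennett, M. Christ, *Remarks on Gaussian-stability for Brascamp–Lieb inequalities*, arXiv:2601.05551.
11. B. Ammari, *Sharp quantitative stability of extremizable Brascamp–Lieb inequalities*, arXiv:2611.39551.
12. B. Ammari, A. Figalli, *Quantitative stability without optimizers: sharp Gaussian approximation for Brascamp–Lieb inequalities*, arXiv:2612.02326.
13. T. Courtade, M. Fathi, A. Pananjady, *Quantitative stability of the entropy power inequality*, IEEE Trans. Inform. Theory 64 (2018).
14. R. Eldan, D. Mikulincer, *Stability of the Shannon–Stam inequality via the Föllmer process*, arXiv:1903.07140.
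15. N. El Fartass, L. Gavalakis, I. Kontoyiannis, *$L^1$ stability of the entropy power inequality in $\mathbb R^d$ without moment assumptions*, arXiv:2611.27790.
16. J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. 13 (2025).
17. J. Bennett, A. Carbery, M. Christ, T. Tao, *The Brascamp–Lieb inequalities: finiteness, structure and extremals*, Geom. Funct. Anal. 17 (2008).
18. J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. Henri Poincaré Probab. Stat. 49 (2013).
19. J. Jacod, A. Shiryaev, *Limit Theorems for Stochastic Processes*, 2nd ed., Springer, 2003, Chapters IV–V.
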